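\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{as}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\av}{\mathrm{av}}
\newcommand{\slab}{\mathrm{sl}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bD}{\mathbf D}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}

\title[Scattering matrices at all non-threshold energies]{Unitary scattering matrices at all non-threshold energies in long-range $N$-body problems}
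\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$-body Schr\"odinger operators with potentials decaying like $|x|^{-\mu}$, $\mu>\sqrt3-1$, including Coulomb potentials. At every energy which is neither a threshold nor an eigenvalue, we prove that each generalized eigenfunction in the Agmon--H\"ormander space is asymptotically a sum of spherical waves over all open channels, and that its incoming data are arbitrary and determine it. The resulting scattering matrix is unitary, strongly continuous in the energy, and equivalent to the one defined by wave operators. This proves a conjecture of Skibsted for all $N$. The expansion of the radial derivative and the conservation of flux are obtained at every real energy, thresholds included.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
A scattering matrix can be read off from the behavior of wave packets at large times, or from the behavior of generalized eigenfunctions at large distances. The first description gives a unitary operator, but only for almost every energy. The second makes sense at a fixed energy, but its unitarity depends on knowing that the spherical waves of the open channels carry the whole flux. In this paper we prove that they do so at every energy, for any number of particles and for a class of long-range potentials containing the Coulomb potential.

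The model for our results is the two-body problem. Let $\partial^\nu V(x)=O(|x|^{-\mu-|\nu|})$ on $\mathbb R^n$ with $\mu>0$, let $\lambda>0$, and let $K$ be a suitable solution of $|\nabla K|^2+V=\lambda$. G\^atel and Yafaev \cite{GY} showed that a solution of $(-\Delta+V-\lambda)u=0$ with $\int_{|x|<\rho}|u|^2dx=O(\rho)$ behaves in the mean like
$$|x|^{-(n-1)/2}\bigl(e^{iK}g_+(\hat x)+e^{-iK}g_-(\hat x)\bigr),\qquad \hat x:=x/|x|.$$
Either of $g_\pm\in L^2(\mathbb S^{n-1})$ can be prescribed and determines $u$. The map $g_-\mapsto g_+$ is unitary, and up to a phase and a reflection it is the scattering matrix of the time-dependent theory.

To describe the $N$-body problem, let $X=\mathbb R^n$ and let $\{X_a\}_{a\in\mathcal A}$ be a finite family of distinct subspaces, closed under intersection and containing $X_{a_{\min}}=X$ and $X_{a_{\max}}=\{0\}$. We write $a\le b$ if $X_a\supset X_b$. We set $X^a:=X_a^\perp$ and $n_a:=\dim X_a$, and decompose $x=x_a+x^a$, $x^a=\Pi^ax$, and $\nabla=\nabla_a+\nabla^a$. For $a\ne a_{\max}$ let $C_a$ be the unit sphere of $X_a$ and $C_a':=C_a\setminus\bigcup_{b\nleq a}X_b$. The sets $C_a'$ form a partition of $\mathbb S^{n-1}$. The Hamiltonian and the subsystem Hamiltonians are
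$$H:=-\Delta+\sum_{b\in\mathcal A}V_b(x^b),\qquad H^a:=-\Delta^a+V^a,\quad V^a:=\sum_{b\le a}V_b(x^b),$$
where $V_{a_{\min}}=0$ and $H^{a_{\min}}=0$ on $\mathbb C$. For each $a\ne a_{\max}$ we fix an orthonormal basis of the pure point subspace $\mathcal H_{pp}(H^a)$ consisting of eigenfunctions, $H^au_\alpha=E_\alpha u_\alpha$. The labels $\alpha$ are the channels, and the $E_\alpha$ form the set $\cT(H)$ of thresholds. Channels $\alpha$ and $\beta$ always belong to $a$ and $b$ respectively.

For smooth short-range potentials, Vasy \cite{Va} defined the entries $\Sigma_{\beta\alpha}(\lambda)$ of the scattering matrix by weak asymptotics of generalized eigenfunctions and related them to the entries $\hat S_{\beta\alpha}(\lambda)$ of the time-dependent theory. Ashida \cite{As} obtained this relation for $\mu>1/2$ and almost every $\lambda$. These results treat one pair of channels at a time, and they require $u_\alpha$ and $u_\beta$ to be non-threshold, hence rapidly decreasing, eigenfunctions.

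Skibsted \cite{Sk1} treated decaying eigenfunctions for all $\mu>0$. He also treated arbitrary channels for $\mu>\sqrt3-1$, the range in which Derezi\'nski \cite{De} proved asymptotic completeness. In this range he constructed the whole scattering matrix as a weakly continuous contraction away from thresholds and eigenvalues. For almost every energy he showed that it is unitary, strongly continuous, and characterized by the asymptotics of generalized eigenfunctions. He conjectured that no exceptional null set is needed. He proved this for $N=3$ in \cite{Sk2} and for short-range potentials in \cite{Sk3}. Both papers leave the long-range case with $N\ge4$ open, in particular for Coulomb systems.

We prove the conjecture for all $N$ under the assumptions of \cite{Sk1}. Thus for $\mu>\sqrt3-1$ Ashida's relation extends to all channels and gives a unitary operator at each energy outside thresholds and eigenvalues. The main step is an expansion of the radial derivative of a solution. It does not use the limiting absorption principle for $H$, and so it also holds at thresholds. We obtain nothing new for $\mu\le\sqrt3-1$. Our conclusions imply asymptotic completeness, which to our knowledge is open for $1/2<\mu\le\sqrt3-1$ without further hypotheses.

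The proof is local on the sphere at infinity. Near $\omega_0\in C_a'$ we regard $s=x\cdot\omega_0$ as a time, and approximate a solution by orbits of a unitary evolution on $L^2(\omega_0^\perp)$ with a bounded generator. In this Hilbert space an orthogonal projection separates the states which leave $X_a$ at a positive angle from those which do not. The latter turn out to be bound states of $H^a$. The former contribute only to directions in $C_b'$ with $b<a$, and these are handled by induction.

Several ingredients are borrowed. A spatial coordinate is used as a time in H\"ormander's treatment of the two-body problem \cite[Chapter XXX]{Ho}. The convex functions, the radiation estimates and the localization by first order operators are due to Yafaev \cite{Ya}. The rescaled convex function in section \ref{sec6}, and the way in which it produces the exponent $\sqrt3-1$, are due to Derezi\'nski \cite{De}. The last two tools were first combined in a stationary setting in \cite{Sk1}. We prove the versions that we need.

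The paper is arranged as follows. Section \ref{sec2} contains the main results and the facts we quote. Section \ref{sec3} deals with channel waves and section \ref{sec4} with radiation estimates. The evolutions in $s$ are introduced in section \ref{sec5} and analyzed in section \ref{sec6}. In section \ref{sec7} we prove the expansion theorem, and in section \ref{sec8} we apply it to generalized Fourier transforms and scattering matrices.

\section{Some preliminaries and the main results}\label{sec2}
Throughout the paper we impose the condition of \cite{Sk1,Sk2}.

\begin{as}\label{ass}
There is $\mu\in(\sqrt3-1,1)$ such that for $a\neq a_{\min}$ we have $V_a=V_a^s+V_a^l$, with real-valued terms satisfying the following.
\begin{itemize}
\item[(1)] $V_a^s(-\Delta^a+1)^{-1}$ is compact and $|x^a|^{1+\mu}V_a^s(-\Delta^a+1)^{-1}$ is bounded.
\item[(2)] $V_a^l\in C^\infty(X^a)$ and $\partial^\nu V_a^l=O(|x^a|^{-\mu-|\nu|})$ for all $\nu$.
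\end{itemize}
\end{as}

Inner products are linear in the first argument. We write $\jb x:=(1+|x|^2)^{1/2}$, $r:=|x|$, $r_a:=|x_a|$, $D:=-i\nabla$ and $D_r:=\hat x\cdot D$. Fix $\theta\in C^\infty(\mathbb R)$ with $\theta(t)=1$ for $t\le1$, $\theta(t)=0$ for $t\ge2$, and $\theta'=-\chi^2$ for a real $\chi\in C_0^\infty(\mathbb R)$. We set $\eta:=1-\theta$, and we may take for $\eta$ the cutoff function used in \cite{Sk1,Sk2}.

Let $I_a^l:=\sum_{b\nleq a}V_b^l$, $I_a^s:=\sum_{b\nleq a}V_b^s$ and
$$\tilde I_a(x_a):=\eta(r_a)I_a^l(x_a)\prod_{b\nleq a}\eta\bigl(|\Pi^bx_a|\log\jb{x_a}/\jb{x_a}\bigr).$$
After decreasing $\mu$ slightly we have $\partial^\nu\tilde I_a=O(r_a^{-\mu-|\nu|})$. In the cone over a compact subset of $C_a'$ we have $\tilde I_a=I_a^l$ for large $r_a$. For $E>0$ let $K_a(x_a,E)$ be the real phase function of \cite{II}. For large $r_a$ it satisfies
$$|\nabla_aK_a|^2+\tilde I_a=E,\qquad \partial^\nu(K_a-\sqrt Er_a)=O(r_a^{1-\mu-|\nu|}).$$
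Let $S_{a,\pm}(\xi_a,t)$ be the solutions of the Hamilton--Jacobi equation obtained from $K_a$ by the Legendre transform, as in \cite{II,As,Sk1}. With $J_\alpha v:=u_\alpha\otimes v$ and $\lambda_\alpha:=\lambda-E_\alpha$ we set
\begin{gather*}
W_\alpha^\pm:=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}J_\alpha e^{-i(S_{a,\pm}(D_a,t)+E_\alpha t)},\\
(F_\alpha v)(\lambda,\omega):=(2\pi)^{-n_a/2}2^{-1/2}\lambda_\alpha^{(n_a-2)/4}\int e^{-i\lambda_\alpha^{1/2}\omega\cdot x_a}v(x_a)dx_a,\quad \lambda>E_\alpha,\ \omega\in C_a.
\end{gather*}

We use the spaces $L^{2,l}:=\jb x^{-l}L^2$ and the Agmon--H\"ormander spaces with norms
$$\|f\|_{\cB}:=\sum_{j\ge0}2^{j/2}\|f\|_{L^2(\Omega_j)},\qquad\|u\|_{\cB^*}:=\sup_{j\ge0}2^{-j/2}\|u\|_{L^2(\Omega_j)},$$
where $\Omega_0=\{r<1\}$ and $\Omega_j=\{2^{j-1}\le r<2^j\}$. On $\cB^*$ we put
$$\|u\|_\av^2:=\limsup_{\rho\to\infty}\rho^{-1}\int_{r<\rho}|u|^2dx,\qquad (u,v)_\av:=\lim_{\rho\to\infty}\rho^{-1}\int_{r<\rho}u\bar v\,dx,$$
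the latter when the limit exists. We write $u\simeq v$ if $\|u-v\|_\av=0$. If $v$ is a series, this means that its partial sums converge to $u$ in $\|\cdot\|_\av$. For $\lambda\in\mathbb R$ set
\begin{gather*}
\cD_\lambda:=\{u\in\cB^*\cap H^2_{loc}:(H-\lambda)u\in\cB\},\qquad \cN_\lambda:=\{u\in\cD_\lambda:(H-\lambda)u=0\},\\
\fh_\lambda:=\bigoplus_{E_\alpha<\lambda}L^2(C_a).
\end{gather*}
At energy $\lambda$, sums over $\alpha$ run over the open channels, that is, those with $E_\alpha<\lambda$. There may be infinitely many of them. For an open channel and $g\in L^2(C_a)$ the outgoing $(+)$ and incoming $(-)$ \emph{channel waves} are
$$w_\alpha^\pm[g](x):=u_\alpha(x^a)\,\eta(r_a)r_a^{-(n_a-1)/2}e^{\pm iK_a(x_a,\lambda_\alpha)}g(\hat x_a).$$
Finally, let $\cT_p(H^a):=\bigcup_{b\le a}\sigma_{pp}(H^b)$ and $\cE:=(\min\cT(H),\infty)\setminus\cT_p(H)$.

Our first result is the expansion theorem.

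\begin{thm}\label{expan}
Let $\lambda\in\mathbb R$ and $u\in\cD_\lambda$. There are $Q^\pm u=(Q_\alpha^\pm u)_\alpha\in\fh_\lambda$ with $\|Q^\pm u\|\le\|u\|_\av$ such that $(Q_\alpha^\pm u,g)=(u,w_\alpha^\pm[g])_\av$ for all $g\in L^2(C_a)$. We have
\begin{gather}
D_ru\simeq\sum_\alpha\lambda_\alpha^{1/2}\bigl(w_\alpha^+[Q_\alpha^+u]-w_\alpha^-[Q_\alpha^-u]\bigr),\label{Drexp}\\
\operatorname{Im}(u,(H-\lambda)u)=\sum_\alpha\lambda_\alpha^{1/2}\bigl(\|Q_\alpha^+u\|^2-\|Q_\alpha^-u\|^2\bigr).\label{flux}
\end{gather}
If $\lambda\in\cE$, then also
\begin{equation}\label{uexp}
u\simeq\sum_\alpha\bigl(w_\alpha^+[Q_\alpha^+u]+w_\alpha^-[Q_\alpha^-u]\bigr).
\end{equation}
\end{thm}

Let $(\cR g)(\omega):=g(-\omega)$. The space $\fh_\lambda$ is constant on each component of the open set $\cE$, so that continuity in $\lambda$ makes sense below.

\begin{thm}\label{sme}
For every $\lambda\in\cE$ the maps $Q^\pm:\cN_\lambda\to\fh_\lambda$ are isomorphisms, where $\cN_\lambda$ has the norm of $\cB^*$. Define the Poisson operators $P_\pm(\lambda):=(Q^\mp|_{\cN_\lambda})^{-1}$, let $P_{\alpha,\pm}(\lambda)$ be their restrictions to the summands of $\fh_\lambda$, and set $\Sigma_{\beta\alpha}(\lambda):=Q_\beta^+P_{\alpha,+}(\lambda)$. Then the matrix $\hat S(\lambda)$ with the entries
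\begin{equation}\label{Sform}
\hat S_{\beta\alpha}(\lambda):=e^{i\pi(n_a+n_b-2)/4}(\lambda_\beta/\lambda_\alpha)^{1/4}\Sigma_{\beta\alpha}(\lambda)\cR
\end{equation}
is unitary on $\fh_\lambda$ for every $\lambda\in\cE$, and it is strongly continuous on $\cE$. For all channels $\alpha,\beta$, the operator $F_\beta(W_\beta^+)^*W_\alpha^-F_\alpha^*$ is the direct integral of $\hat S_{\beta\alpha}(\lambda)$.
\end{thm}

For $\lambda\in\cE$ let $R(\lambda\pm i0)$ be the boundary values of the resolvent of $H$, and set $c_\alpha^\pm:=e^{\pm i\pi(n_a-3)/4}\pi^{-1/2}\lambda_\alpha^{1/4}$. Following \cite{As,Sk1}, we define the generalized Fourier transforms $\cG^\pm(\lambda)=(\cG_\alpha^\pm(\lambda))_\alpha:\cB\to\fh_\lambda$ by
$$\cG_\alpha^+(\lambda):=c_\alpha^+Q_\alpha^+R(\lambda+i0),\qquad \cG_\alpha^-(\lambda):=c_\alpha^-\cR Q_\alpha^-R(\lambda-i0).$$

\begin{thm}\label{gfe}
For every $\lambda\in\cE$ the following hold.
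\begin{itemize}
\item[(1)] For $f\in\cB$ we have $Q^\mp R(\lambda\pm i0)f=0$ and
\begin{equation}\label{parseval}
\sum_\alpha\|\cG_\alpha^\pm(\lambda)f\|^2=\pi^{-1}\operatorname{Im}(R(\lambda+i0)f,f).
\end{equation}
The operators $\cG^\pm(\cdot)$ are strongly continuous on $\cE$.
\item[(2)] $\cG^\pm(\lambda)$ map $\cB$ onto $\fh_\lambda$, and
$$\cG_\alpha^+(\lambda)^*=\frac{c_\alpha^-}{2i\lambda_\alpha^{1/2}}P_{\alpha,-}(\lambda),\qquad
\cG_\alpha^-(\lambda)^*=-\frac{c_\alpha^+}{2i\lambda_\alpha^{1/2}}P_{\alpha,+}(\lambda)\cR.$$
\end{itemize}
\end{thm}

\begin{rem}
In the terminology of \cite{Sk2,Sk3}, \eqref{parseval} says that every $\lambda\in\cE$ is stationary complete. For non-threshold channels and $g\in C_0^\infty(C_a')$, Theorem \ref{gfe} (1) gives $P_{\alpha,\pm}(\lambda)g=w_\alpha^\mp[g]-R(\lambda\pm i0)(H-\lambda)w_\alpha^\mp[g]$, which is the definition in \cite{As}. The version of \cite{As} cited here has the quotient in \eqref{Sform} inverted, and the opposite sign in the formula for $\cG_\alpha^-(\lambda)^*$. The constants above are forced by \eqref{flux}.
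\end{rem}

We quote three results from scattering theory.

\begin{lem}[\cite{AIIS}]\label{LAP}
Let $a\ne a_{\min}$. The set $\cT_p(H^a)$ is closed and countable. Locally uniformly in $\lambda\notin\cT_p(H^a)$, the operators $(H^a-\lambda\mp i\epsilon)^{-1}$, $0<\epsilon\le1$, are uniformly bounded from $\cB$ to $\cB^*$, and they converge in $\mathcal L(L^{2,l},L^{2,-l})$, $l>1/2$, as $\epsilon\to0$.
\end{lem}

In particular, for $\lambda\in\cE$ we have $R(\lambda\pm i0)\cB\subset\cD_\lambda$, and $R(\lambda\pm i0)(H-\lambda)v=v$ for compactly supported $v\in H^2(X)$.

\begin{lem}[{\cite{GY}, \cite[Theorems 1.5 and 1.10]{IS}}]\label{onebody}
Let $E>0$, $v\in\cB^*(X_a)\cap H^2_{loc}$ and $(-\Delta_a+\tilde I_a-E)v\in\cB(X_a)$. Then there are $g_\pm\in L^2(C_a)$ such that $v\simeq\sum_\pm\eta(r_a)r_a^{-(n_a-1)/2}e^{\pm iK_a(x_a,E)}g_\pm(\hat x_a)$ on $X_a$.
\end{lem}

For $n_a\ge2$ the references give the expansion for the range of the outgoing resolvent and for solutions of the homogeneous equation, and $v$ is a sum of two such functions. For $n_a=1$ the lemma follows by variation of constants, since $K_a''$ and the elements of $\cB$ are integrable at infinity.

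\begin{lem}[{\cite{Sk1}; see also \cite[Section 2.2]{Sk2}}]\label{Skib}
The operators $W_\alpha^\pm$ exist for all channels. For each sign they are isometries with mutually orthogonal ranges, intertwining $H$ and $-\Delta_a+E_\alpha$. For $f\in\cB$ the function $\cG_\alpha^\pm(\lambda)f$ is weakly continuous on $\cE\cap(E_\alpha,\infty)$, and it equals $(F_\alpha(W_\alpha^\pm)^*f)(\lambda)$ almost everywhere.
\end{lem}

Lemma \ref{Skib} is used only in section \ref{sec8}.

\section{Channel waves}\label{sec3}
In sections \ref{sec3}--\ref{sec7} the energy $\lambda\in\mathbb R$ is fixed. A continuous map $Z:\mathbb S^{n-1}\to X$ is called \emph{compatible} if $Z(\omega)\in X_b$ whenever $\omega\in X_b$. An example is $Z(\omega)=\omega$.

\begin{lem}\label{waves}
\begin{itemize}
\item[(1)] $(w_\alpha^\pm[g],w_\alpha^\pm[g'])_\av=(g,g')$. Waves with different channels or different signs are orthogonal for $(\cdot,\cdot)_\av$.
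\item[(2)] If $q\in C(\mathbb S^{n-1})$, then $q(\hat x)w_\alpha^\pm[g]\simeq w_\alpha^\pm[qg]$.
\item[(3)] If $g$ is smooth and $Z$ is compatible, then $Z(\hat x)\cdot Dw_\alpha^\pm[g]\simeq\pm\lambda_\alpha^{1/2}w_\alpha^\pm[(Z\cdot\omega)g]$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\|\varphi\otimes v\|_\av\le\|\varphi\|\,\|v\|_\av$ for $\varphi\in L^2(X^a)$ and $v\in\cB^*(X_a)$. Hence we may approximate $u_\alpha$ and $\nabla^au_\alpha$ by compactly supported functions, and in (1) we may assume that the amplitudes are supported in compact subsets of $C_a'$ and $C_b'$. If $x^a$ stays bounded and $r\to\infty$, then $\hat x-\hat x_a\to0$ and $r-r_a\to0$. This gives (2). It also gives (3), because $\Pi^aZ(\hat x_a)=0$ and $\nabla_aK_a-\lambda_\alpha^{1/2}\hat x_a\to0$.

In (1), if $a\neq b$ the approximating functions have disjoint supports near infinity. If $a=b$, integration in $x^a$ produces the factor $(u_\alpha,u_\beta)$. For $\alpha=\beta$ and opposite signs we use $\rho^{-1}\int_1^\rho e^{2iK_a(t\omega,\lambda_\alpha)}dt\to0$, which follows from $\partial_tK_a(t\omega,\lambda_\alpha)\to\lambda_\alpha^{1/2}$.
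\end{proof}

Let $\cW_\lambda$ be the closure in $\cB^*$, for the seminorm $\|\cdot\|_\av$, of the span of the channel waves. By Lemma \ref{waves} it is invariant under multiplication by continuous functions of $\hat x$, and each $v\in\cW_\lambda$ has an orthogonal expansion
\begin{equation}\label{orthexp}
v\simeq\sum_{\alpha,\pm}w_\alpha^\pm[g_\alpha^\pm],\qquad (g_\alpha^\pm,g)=(v,w_\alpha^\pm[g])_\av .
\end{equation}
Our main task is to show that $D_ru\in\cW_\lambda$ for $u\in\cD_\lambda$.

\section{Convex functions and radiation estimates}\label{sec4}
This section is an adaptation of the method of \cite{Ya}. Let $\cB_2^*$ be the space of $v$ with $\partial^\nu v\in\cB^*$ for $|\nu|\le2$. The potentials are infinitesimally $\Delta$-bounded, so the elliptic estimate applied with the cutoffs $\theta(r/\rho)$ gives
\begin{equation}\label{ell}
\|u\|_{\cB_2^*}\le C(\|u\|_{\cB^*}+\|(H-\lambda)u\|_{\cB}),\qquad u\in\cD_\lambda.
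\end{equation}
Since $\cB^*\subset L^{2,-(1+\mu)/2}$, Assumption \ref{ass} shows that for $c>0$
\begin{equation}\label{short}
1_{\{|x^b|\ge c\jb x\}}V_b^s:\cB_2^*\to L^{2,(1+\mu)/2}\subset\cB\quad\text{is bounded}.
\end{equation}

\begin{dfn}
A real function $m\in C^\infty(X)$ is admissible if it is homogeneous of degree one for large $r$, and there is $c>0$ such that $\nabla^bm=0$ on $\{|x^b|\le c\jb x\}$ for every $b\in\mathcal A$.
\end{dfn}

We denote by $m_\infty$ the homogeneous function which agrees with $m$ for large $r$. The field $\nabla m_\infty$ is compatible. We write $m''$ for the Hessian and $m''[\xi]:=m''\xi\cdot\bar\xi$.

\begin{lem}\label{convex}
\begin{itemize}
\item[(1)] Let $\omega\in C_a'$. There is a convex admissible $\ell$ with $\ell\ge r$ and $\ell=2$ near $0$, which is a positive multiple of $|x_a|$ for large $x$ in a conic neighborhood of $\omega$.
\item[(2)] For any admissible $m$ there is a convex admissible $\ell$ with $\pm m''\le\ell''$ for large $r$. In particular $|m''\xi\cdot\bar\xi'|^2\le\ell''[\xi]\,\ell''[\xi']$ there.
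\end{itemize}
\end{lem}

\begin{proof}
(1) For small $\epsilon>0$ and parameters $t_b\in[1+\epsilon^{n_b},1+2\epsilon^{n_b}]$, $b\ne a_{\max}$, set $\ell_t(x):=\max_bt_b|x_b|\ge r$. Let $x\in X_c$ be a unit vector and let the maximum be attained at $b$. We claim that $X_b\subset X_c$. Indeed, $|x_b|\ge1/t_b$ gives $|x^b|^2\le4\epsilon^{n_b}$. For $X_d:=X_b\cap X_c$ we have $|x^d|\le C(|x^b|+|x^c|)=C|x^b|$, so that $|x_d|\ge1-C'\epsilon^{n_b}>0$. If $d\ne b$, then for small $\epsilon$
$$t_d|x_d|\ge(1+\epsilon^{n_b-1})(1-C'\epsilon^{n_b})>1+2\epsilon^{n_b}\ge t_b|x_b|,$$
a contradiction. By compactness, $\ell_t$ depends only on $x_c$ in a conic neighborhood of $X_c\setminus\{0\}$ which is independent of $t$. For small $\epsilon$ the maximum near $\omega$ is attained only at $a$, because $|\omega_b|<1$ for $b\nleq a$ and $t_b<t_a$ for $b<a$.

Let $\bar\ell$ be the average of $\ell_t$ against a product of smooth probability densities in the variables $t_b$. It is convex. It is smooth near any $x\neq0$: the indices with $x_b=0$ can be omitted from the maximum, and for the others we take $t_b|x_b|$ as integration variables. Now set $\ell:=G(\bar\ell)$, where $G$ is smooth and convex, $G(t)=2$ for $t\le1$ and $G(t)=t$ for $t\ge3$.

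(2) For large $x$ in a conic neighborhood of $\omega\in C_a'$, $m$ is a homogeneous function of $x_a$. Hence $m''=O(r^{-1})$ vanishes on $X^a\oplus\mathbb Rx_a$. The Hessian of $|x_a|$ is $|x_a|^{-1}\Pi_a^\perp(x)$, where $\Pi_a^\perp(x)$ is the orthogonal projection onto $X_a\ominus\mathbb Rx_a$. Thus a multiple of the function in (1) works near $\omega$, and a finite sum of such functions works in all directions.
\end{proof}

For admissible $m$ with constant $c$, put $\theta_b:=\theta(4|x^b|/(c\jb x))$ and
$$M:=\tfrac12(\nabla m\cdot D+D\cdot\nabla m),\qquad V_m:=\sum_b(1-\theta_b)V_b^s.$$
Near $\supp\theta_b$ the operator $M$ differentiates only along $X_b$. Therefore
\begin{equation}\label{comm}
\begin{gathered}
i[H-V_m,M]=2D\cdot m''D+q_m,\\
q_m:=-\tfrac12\Delta^2m-\sum_b\nabla m\cdot(\nabla V_b^l+V_b^s\nabla\theta_b).
\end{gathered}
\end{equation}
This holds for forms on $C_0^\infty$, and by density for maps $H^2_{loc}\to H^{-2}_{loc}$. By \eqref{short} and admissibility, $V_m$ and $q_m$ are bounded from $\cB_2^*$ to $L^{2,(1+\mu)/2}$.

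Suppose that $u\in\cB_2^*$ and that the restriction of $(H-\lambda)u$ to $\supp m$ is in $\cB$. Since $M=D\cdot\nabla m+\frac i2\Delta m$, \eqref{comm} gives
\begin{equation}\label{loceq}
(H-V_m-\lambda)Mu=D\cdot\mathbf f+f_0,\qquad \mathbf f=-2im''Du+\mathbf f_1,
\end{equation}
where $f_0$ and $\mathbf f_1=(\nabla m)(H-V_m-\lambda)u$ belong to $\cB$ and are supported in $\supp m$.

\begin{lem}\label{rad}
Let $\ell$ be convex and admissible, let $\cV\in C^1(X)$ be real and bounded, and let $L=-\Delta+V^a+\cV$ for some $a\in\mathcal A$. Then for $v\in\cB_2^*$
$$\int\ell''[\nabla v]dx\le C\|v\|_{\cB_2^*}^2+C\int\bigl\{|(L-\lambda)v|(|v|+|\nabla v|)+|\nabla\cV||v|^2\bigr\}dx.$$
In particular $\int\ell''[\nabla u]dx\le C(\|u\|_{\cB^*}+\|(H-\lambda)u\|_\cB)^2$ for $u\in\cD_\lambda$.
\end{lem}

\begin{proof}
Apply \eqref{comm} with $m=\ell$, omitting the potentials with $b\nleq a$, to $v_\rho:=\theta(r/\rho)v$. We obtain
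$$2\int\ell''[\nabla v_\rho]dx\le2|((L-V_\ell-\lambda)v_\rho,Mv_\rho)|+|((q_\ell-\nabla\ell\cdot\nabla\cV)v_\rho,v_\rho)|.$$
The $\cB$-norms of $[\Delta,\theta(r/\rho)]v$, $V_\ell v_\rho$ and $q_\ell v_\rho$ are at most $C\|v\|_{\cB_2^*}$, uniformly in $\rho\ge1$. Fatou's lemma gives the first assertion. The second follows from \eqref{ell}.
\end{proof}

\begin{lem}\label{radial}
If $u\in\cD_\lambda$ and $Z$ is compatible, then $Z(\hat x)\cdot Du\simeq(Z(\hat x)\cdot\hat x)D_ru$.
\end{lem}

\begin{proof}
Subtracting $(Z\cdot\omega)\omega$, we may assume $Z(\omega)\cdot\omega=0$. Let $\epsilon>0$ and $\omega\in C_b'$. Then $Z(\omega)=\Pi_b^\perp(\omega)Z(\omega)$, so $|Z-\Pi_b^\perp Z|<\epsilon$ in a conic neighborhood $\Omega$ of $\omega$. If $\Omega$ is small, Lemmas \ref{convex} (1) and \ref{rad} give $1_\Omega\Pi_b^\perp\nabla u\in L^{2,-1/2}$, and hence $1_\Omega\Pi_b^\perp\nabla u\simeq0$. Cover the sphere by finitely many such sets and make them disjoint. We obtain $\|Z\cdot Du\|_\av\le\epsilon\|\nabla u\|_\av$.
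\end{proof}

\section{First order evolutions near a regular direction}\label{sec5}
In this section and the next we fix $a\neq a_{\max}$ and $\omega_0\in C_a'$. We write
$$x=s\omega_0+y+z,\qquad y\in Y:=X_a\ominus\mathbb R\omega_0,\quad z=x^a,$$
and set $X':=Y\oplus X^a$, $\cK:=L^2(X')$ and $h:=-\Delta_y+H^a$, with domain $H^2(X')$. Let $P$ be the orthogonal projection onto $L^2(Y)\otimes\mathcal H_{pp}(H^a)$. Functions on $X$ are regarded as $\cK$-valued functions of $s$, and we use the slab average
$$\|v\|_\slab^2:=\limsup_{\rho\to\infty}\rho^{-1}\int_1^\rho\|v(s)\|^2ds.$$
It dominates $\|v\|_\av$ if $v$ is supported in $\{s\ge1\}$.

Let $\Gamma_\epsilon:=\{s>0,\ |y|\le\epsilon s,\ |z|\le\epsilon s\}$. Choose $\epsilon_0>0$ so that $|x^b|\ge c|x|$ on $\Gamma_{2\epsilon_0}$ for some $c>0$ and all $b\nleq a$. Let $\zeta_0$ be a smooth real function supported in $\Gamma_{2\epsilon_0}$, equal to $1$ on $\Gamma_{\epsilon_0}\cap\{s\ge1\}$ and homogeneous of degree zero for large $r$. Define
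$$\cV_0(x):=\tilde I_a(x_a),\qquad \cV_1(x):=\cV_0(x)+\zeta_0(x)(I_a^l(x)-I_a^l(x_a)).$$
For $s_0\ge2$ large we have $\cV_1=I_a^l$ on $\Gamma:=\Gamma_{\epsilon_0}\cap\{s\ge s_0\}$. For $s\ge1$ and $j=0,1$,
\begin{equation}\label{Vest}
|\partial^\nu\cV_j|\le C_\nu s^{-\mu-|\nu|},\qquad|\cV_1-\cV_0|\le C|z|s^{-1-\mu}.
\end{equation}
For functions supported in $\Gamma$ the seminorms $\|\cdot\|_\av$ and $\|\cdot\|_\slab$ are equivalent. For such functions, $\cB$ and $s^{-1-\epsilon}\cB^*$, $\epsilon>0$, are contained in $L^1(ds;\cK)$.

For operators on $\cK$ depending on $s\ge1$, the symbol $O(s^t)$ refers to the operator norm, and $O_2(s^t)$ to the norm as a form on $H^2(X')\times H^2(X')$. We write $O(s^{t-})$ for $O(s^{t-\epsilon})$ with some $\epsilon>0$.

Let $I$ be a bounded open interval with $\bar I\subset(-\infty,\lambda)$. Since $h$ is bounded below, there are real functions $\gamma\in C_0^\infty(\mathbb R)$ and $\kappa\in\mathbb R+C_0^\infty(\mathbb R)$ with
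$$\kappa(E)=(\lambda-E)^{1/2}\ \text{on } I,\qquad \kappa'=-\gamma^2\ \text{on } I\cup\sigma(h).$$
The letter $\psi$ denotes a real function in $C_0^\infty(I)$. We abbreviate $\kappa(h)$, $\gamma(h)$, $\psi(h)$ to $\kappa$, $\gamma$, $\psi$.

For $f\in C_0^\infty(\mathbb R)$ the Helffer--Sj\"ostrand formula reads $f(h)=\int R_w\,d\mu_f(w)$, where $R_w=(h-w)^{-1}$ and $\mu_f$ has a compactly supported density vanishing to infinite order on $\mathbb R$. Since $[R_w,S]=-R_w[h,S]R_w$, it shows that
\begin{equation}\label{HS1}
[h,S]=O_2(s^t)\quad\Longrightarrow\quad[f(h),S]=O(s^t).
\end{equation}
In particular $\|[f(h),q]\|\le C\|\nabla q\|_\infty$ for Lipschitz functions $q$. If $S_1:H^2(X')\to\cK$ is symmetric, then $R_wS_1R_w=R_w^2S_1+R_w^2[h,S_1]R_w$. Hence
\begin{equation}\label{HS2}
\begin{split}
&i[h,S]=S_1+O_2(s^t)\ \text{ and }\ [h,S_1]=O_2(s^t)\\
&\qquad\Longrightarrow\quad-i[\kappa,S]=\gamma^2S_1+O(s^t).
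\end{split}
\end{equation}

We approximate $(\lambda-h-\cV_j)^{1/2}$ by the bounded self-adjoint operators
$$k_j(s):=\kappa-\gamma\cV_j(s)\gamma,$$
and define unitary operators $U_j^\pm(s)$ by $D_sU_j^\pm=\pm k_jU_j^\pm$ and $U_j^\pm(1)=1$, where $D_s=-i\partial_s$. The operator $k_0$ commutes with the bounded Borel functions of $H^a$.

\begin{lem}\label{approx}
We have
\begin{equation}\label{ksq}
[\psi,k_j]=O(s^{-1-\mu}),\quad\partial_sk_j=O(s^{-1-\mu}),\quad\psi(k_j^2+h+\cV_j-\lambda)=O(s^{-2\mu}).
\end{equation}
For $\varphi\in\cK$ the function $w(s):=\eta(s)\psi U_j^\pm(s)\varphi$ satisfies
\begin{equation}\label{west}
\begin{gathered}
\|\partial^\nu w(s)\|\le C\|\varphi\|\quad(|\nu|\le2),\\
\|(D_s^2+h+\cV_j-\lambda)w(s)\|\le Cs^{-2\mu}\|\varphi\|.
\end{gathered}
\end{equation}
Moreover $\int\ell''[\nabla w]dx\le C\|\varphi\|^2$ for every convex admissible $\ell$ on $X$.
\end{lem}

\begin{proof}
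By \eqref{Vest} and \eqref{HS1} we have $[f(h),\cV_j]=O(s^{-1-\mu})$, and the first two estimates follow. We also get $k_j^2=\kappa^2-2\kappa\gamma^2\cV_j+O(s^{-2\mu})$. On $I$ we have $\kappa(E)^2=\lambda-E$ and $2\kappa\gamma^2=1$, which proves \eqref{ksq}. Since $\psi$ maps $\cK$ to $H^2(X')$ and $D_s^2U_j^\pm=(k_j^2\pm D_sk_j)U_j^\pm$, we obtain \eqref{west}. The last assertion follows from Lemma \ref{rad} with $\cV=\cV_j$, because $2\mu>1$.
\end{proof}

\begin{lem}\label{bound}
If $\varphi\in\Ran P$, then $\eta(s)\psi U_0^\pm(s)\varphi\in\cW_\lambda$.
\end{lem}

\begin{proof}
By density we may take $\varphi=u_\alpha\otimes\varphi'$ with $\varphi'\in\mathcal S(Y)$. If $E_\alpha\ge\lambda$, the function vanishes. Otherwise it equals $J_\alpha v$ with $v=\eta\psi U_0^\pm\varphi'$, where for the rest of the proof $h$ is replaced by $-\Delta_y+E_\alpha$ on $L^2(Y)$. Since $[y,k_0]$ is uniformly bounded, $\|\jb yU_0^\pm\varphi'\|=O(s)$. For $s\ge2$,
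$$e:=(-\Delta_a+\tilde I_a-\lambda_\alpha)v=SU_0^\pm\varphi',\qquad S:=\psi(k_0^2\pm D_sk_0)+(h+\cV_0-\lambda)\psi.$$
We have $S=O(s^{-2\mu})$. The terms of $S$ not containing $\cV_0$ cancel, so $[y,S]=O(s^{-\mu})$. Thus $\|\jb{x_a}^te(s)\|=O(s^{t-2\mu})$ for $t=0,1$, and by interpolation for $t=3/4$. It follows that $e\in L^{2,3/4}(X_a)\subset\cB(X_a)$, and Lemma \ref{onebody} applies.
\end{proof}

\section{Asymptotic behaviors of the first order evolutions}\label{sec6}
In this section we prove the following proposition.

\begin{pro}\label{dich}
\begin{itemize}
\item[(1)] For every $\varphi\in\cK$ and each sign there is $\varphi_0\in\Ran P$ such that for $\psi\in C_0^\infty(I)$
$$\lim_{\epsilon\to0}\bigl\|\theta(|z|/(\epsilon s))\,\psi\,(U_1^\pm\varphi-U_0^\pm\varphi_0)\bigr\|_\slab=0.$$
\item[(2)] For every $\varphi_0\in\Ran P$ and each sign there is $\varphi\in\cK$ such that $\|U_1^\pm(s)\varphi-U_0^\pm(s)\varphi_0\|\to0$ as $s\to\infty$.
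\end{itemize}
\end{pro}

Complex conjugation exchanges the signs, so we consider only $U_j:=U_j^+$. For $a=a_{\min}$ we have $U_0=U_1$ and $P=1$, so we assume $a\ne a_{\min}$. Fix $\sqrt3-1<\delta<\delta'<\mu$. We shall use the inequalities
\begin{equation}\label{expo}
2\delta>\delta(1+\mu)>2-\delta,\qquad\delta>5/7>2/3.
\end{equation}
The Heisenberg derivatives $\bD_j:=\partial_s-i[k_j,\cdot\,]$ satisfy $\partial_s(U_j^*SU_j)=U_j^*(\bD_jS)U_j$.

Let $p:=-i\nabla_z$. We call $Z=v_s(z)\cdot p$ \emph{tangential} if the vector fields $v_s$ on $X^a$ are uniformly bounded, have Lipschitz constants $O(s^{-\delta})$, and satisfy $\Pi^bv_s(z)=0$ for $|z^b|\le cs^\delta$ and all $b\le a$, with some $c>0$. Let $\fA$ be the algebra of operator families generated by the following:
\begin{itemize}
\item the families which are $O(s^{-\delta})$;
\item uniformly bounded functions $q_s(y,z)$ with Lipschitz constants $O(s^{-\delta})$;
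\item $f(h)$, $Zf(h)$ and $f(h)Z$, where $f\in C_0^\infty(\mathbb R)$ and $Z$ is tangential.
\end{itemize}

\begin{lem}\label{calc}
If $Z$ is tangential, then $[V^a,Z]=O_2(s^{-\delta(1+\mu)})$ and $[h,Z]=O_2(s^{-\delta})$. If $S,S'\in\fA$, then $[S,S']=O(s^{-\delta})$ and $[k_j-\kappa,S]=O(s^{-\mu-\delta})$.
\end{lem}

\begin{proof}
We have $v_s\cdot\nabla V_b^l=O(s^{-\delta(1+\mu)})$. Split
\begin{equation}\label{split}
V_b^s=\theta(4|z^b|/(cs^\delta))V_b^s+\eta(4|z^b|/(cs^\delta))V_b^s.
\end{equation}
The first term depends only on $z^b$, and near its support $Z$ differentiates only along $X_b$. So it commutes with $Z$. The second term has norm $O(s^{-\delta(1+\mu)})$ from $H^2(X')$ to $\cK$. This proves the first estimate. The second follows, since the form $[\Delta,Z]$ on $H^2\times H^2$ can be written with only first derivatives of $v_s$.

By \eqref{HS1}, $[f(h),Z]$ and $[f(h),q_s]$ are $O(s^{-\delta})$, and so is $[Z,q_s]$. Let $f_3=1$ on the supports of $f_1$ and $f_2$. Then
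$$Z_1f_1(h)Z_2f_2(h)=(f_1f_2)(h)\,f_3(h)Z_1Z_2f_3(h)+O(s^{-\delta}).$$
The right side is symmetric in the indices $1,2$ up to $O(s^{-\delta})$, because $[Z_1,Z_2]$ is of first order with coefficients $O(s^{-\delta})$. Thus the generators of $\fA$ commute up to $O(s^{-\delta})$. Finally, $s^\mu(k_j-\kappa)\in\fA$.
\end{proof}

Apply Lemma \ref{convex} (1) to the space $X^a$ with the subspaces $X_b\cap X^a$, $b\le a$. We denote the resulting convex function by $\ell^a$, and set $\zeta:=z/s^\delta$ and $\ell_s(z):=s^\delta\ell^a(\zeta)$. By homogeneity, $\ell^a-\zeta\cdot\nabla\ell^a$ and $(\ell^a)''\zeta$ have compact support. Hence
\begin{equation}\label{ls}
|z|\le\ell_s\le C(|z|+s^\delta),\qquad\partial_s\ell_s=O(s^{\delta-1}).
\end{equation}
The square root of a nonnegative matrix function with bounded second derivatives is Lipschitz \cite[Theorem 5.2.3]{SV}. So $\sigma:=((\ell^a)''(\zeta))^{1/2}$ and $\sigma\zeta$ are bounded Lipschitz functions of $\zeta$. Since $\sigma\Pi^b=0$ for small $|\zeta^b|$, the components of $\sigma p$ are tangential. We define
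$$Z_s:=\nabla\ell_s\cdot p+p\cdot\nabla\ell_s,\qquad B:=\gamma Z_s\gamma,\qquad T:=s^{-\delta/2}\sigma\bigl(2p\gamma^2-\tfrac\delta2s^{\delta-1}\zeta\bigr).$$
Then $B$ and the components of $s^{\delta/2}T$ belong to $\fA$.

\begin{lem}\label{DB}
We have $\bD_j\ell_s=B+O(s^{\delta-1})$ and $\bD_jB=T^*T+O(s^{\delta-2})$.
\end{lem}

\begin{proof}
We have $i[h,\ell_s]=Z_s$ and $[k_j-\kappa,\ell_s]=O(s^{-\mu})$. The first formula therefore follows from \eqref{HS2}, \eqref{ls} and Lemma \ref{calc}.

By Lemma \ref{calc} and \eqref{expo},
$$i[h,Z_s]=S_1-\Delta^2\ell_s+i[V^a,Z_s]=S_1+O_2(s^{\delta-2}),\qquad S_1:=4s^{-\delta}p\cdot\sigma^2p.$$
We claim that $[h,S_1]=O_2(s^{-2\delta})$. The matrix $\sigma^2$ is smooth, and $[\Delta,S_1]$ is of third order with coefficients $O(s^{-2\delta})$. For the long-range potentials we use $\sigma^2\nabla V_b^l=O(s^{-\delta(1+\mu)})$. In \eqref{split} the first term commutes with $S_1$, and the second contributes $O_2(s^{-\delta-\delta(1+\mu)})$. This proves the claim. By \eqref{HS2} and \eqref{HS1},
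$$-i[\kappa,B]=\gamma^3S_1\gamma+O(s^{\delta-2})=\gamma^2S_1\gamma^2+O(s^{\delta-2}).$$
Since $\partial_s\nabla\ell_s=-\delta s^{-1}\sigma^2\zeta$ and $\sigma^2\zeta\cdot p$ is tangential,
$$\partial_sB=-\delta s^{-1}(\gamma^2p\cdot\sigma^2\zeta+\sigma^2\zeta\cdot p\gamma^2)+O(s^{-1-\delta}).$$
The sum of the two main terms is $T^*T-\frac{\delta^2}4s^{\delta-2}|\sigma\zeta|^2$. Finally, $[k_j-\kappa,B]=O(s^{-\mu-\delta})=O(s^{\delta-2})$.
\end{proof}

We say that a family $G(s)$ of bounded operators from $\cK$ to some $\cK^d$ is \emph{smooth} if $\int_1^\infty\|GU_j\varphi\|^2ds\le C\|\varphi\|^2$ for both $j=0$ and $j=1$. A finite sum of products $G^*G'$ of smooth families is called \emph{integrable}. Families which are $O(s^{-1/2-})$ are smooth, and those which are $O(s^{-1-})$ are integrable. Integration in $s$ gives the usual criterion: if $\Phi$ is uniformly bounded and $\bD_j\Phi$ differs from $G^*G$, or from $-G^*G$, by an integrable family for $j=0,1$, then $G$ is smooth. In particular $T$ is smooth.

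\begin{lem}\label{vel}
The strong limits $B_j:=\lim_{s\to\infty}U_j^*BU_j$ exist, and $\Ran P\subset\ker B_0$. If $\varphi\perp\ker B_j$, then
$$\lim_{\epsilon\to0}\limsup_{s\to\infty}\|\theta(|z|/(\epsilon s))U_j\varphi\|=0.$$
\end{lem}

\begin{proof}
For large $C$ the family $U_j^*BU_j-Cs^{\delta-1}$ is bounded and increasing, so it converges strongly. Since $[k_j,\jb z]$ is bounded, $U_j$ preserves the domain of $|z|$. On this domain Lemma \ref{DB} gives $s^{-1}U_j^*\ell_sU_j\varphi\to B_j\varphi$. This implies strong resolvent convergence \cite[Theorem VIII.25]{RS}, and so
$$U_j^*\theta(\ell_s/(\epsilon s))U_j\to\theta(|B_j|/\epsilon)\quad\text{strongly}.$$
As $\epsilon\to0$ the right side tends strongly to the projection onto $\ker B_j$. Together with \eqref{ls} this proves the last assertion. If $\varphi=u_\alpha\otimes\varphi'$, then $U_0\varphi=u_\alpha\otimes\varphi'(s)$, so $\eta(\ell_s/(\epsilon s))U_0\varphi\to0$ for every $\epsilon$. Hence $\varphi\in\ker B_0$.
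\end{proof}

For $L\ge3$ we set
$$A:=s^{1-\delta'}B,\quad\Theta:=\theta(A),\quad t_L:=\ell_s/(Ls^{\delta'}),\quad\Xi_L:=\theta(t_L),\quad\Phi_L:=\Theta\Xi_L\Theta.$$

\begin{lem}\label{slow}
Let $\varphi\in\ker B_j$. Then $U_{1-j}^*U_j\varphi$ converges as $s\to\infty$, and
\begin{equation}\label{conf}
\lim_{L\to\infty}\limsup_{s\to\infty}\|(1-\Xi_L)U_j\varphi\|=0.
\end{equation}
\end{lem}

\begin{proof}
(i) We first differentiate $\theta(\tau B)$, where $0<\tau(s)\le s^{1-\delta'}$. Write $\theta'(E)=\int e^{itE}g(t)dt$ with $g\in\mathcal S(\mathbb R)$. Duhamel's formula gives
$$\bD_j\theta(\tau B)=\int g(t)\int_0^1e^{iut\tau B}\,\bD_j(\tau B)\,e^{i(1-u)t\tau B}du\,dt.$$
By Lemma \ref{calc}, $\|[e^{it\tau B},T]\|\le C|t|\tau s^{-3\delta/2}$. Insert Lemma \ref{DB}, and move $T^*$ to the left and $T$ to the right. We obtain
\begin{equation}\label{Dtheta}
\begin{split}
\bD_j\theta(\tau B)={}&-\tau'B\chi(\tau B)^2-\tau T^*\chi(\tau B)^2T\\
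&+T^*O(s^{-1/2-})+O(s^{-1/2-})T+O(s^{-1-}),
\end{split}
\end{equation}
with constants independent of $\tau$. Indeed, the factors next to $T^*$ and $T$ are bounded by $C\tau^2s^{-3\delta/2}\le Cs^{2-7\delta/2}$, and $\delta>5/7$. The last term is bounded by $C(\tau^3s^{-3\delta}+\tau s^{\delta-2})\le C(s^{3-6\delta}+s^{\delta-\delta'-1})$.

Take first the constant $\tau=s_1^{1-\delta'}$ and integrate over $s\ge s_1$. Since $\theta(\tau B_j)\varphi=\varphi$, we get for some $\epsilon>0$
$$\|\varphi\|^2-(\Theta U_j\varphi,U_j\varphi)|_{s=s_1}\le C\int_{s_1}^\infty(\|TU_j\varphi\|^2+s^{-1-\epsilon}\|\varphi\|^2)ds.$$
As $0\le\Theta\le1$, it follows that
\begin{equation}\label{Theta}
(1-\Theta)U_j\varphi\to0.
\end{equation}
Next take $\tau=s^{1-\delta'}$. The first two terms in \eqref{Dtheta} become $-G_2^*G_2-G_1^*G_1$, where
$$G_1:=s^{(1-\delta')/2}\chi(A)T,\qquad G_2:=(1-\delta')^{1/2}s^{-1/2}|A|^{1/2}\chi(A).$$
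Hence $G_1$ and $G_2$ are smooth.

(ii) We now differentiate $\Phi_L$. The error bounds in this step are uniform in $L\ge3$. The functions $\Xi_L$ and $\chi_L:=\chi(t_L)$ belong to $\fA$ with uniform constants. Duhamel's formula and Lemma \ref{calc} give
\begin{equation}\label{fA}
[f(A),S]=O(s^{1-2\delta})\qquad(f'\in C_0^\infty(\mathbb R),\ S\in\fA).
\end{equation}
Each of $G_1$, $G_2$, $T$ is a scalar of size $O(s^{1/2-\delta})$ times a product of operators of the two types in \eqref{fA}. So their commutators with $\Theta$ and $\Xi_L$ are $O(s^{3/2-3\delta})=O(s^{-1/2-})$. By \eqref{Dtheta}, the families $(\bD_j\Theta)\Xi_L\Theta$ and $(\bD_j\Theta)(1-\Xi_L)\Theta$ are therefore finite sums of terms $G^*O(1)G'$, with $G,G'$ among $G_1$, $G_2$, $T$ and $s^{-1/2-\epsilon}$.

We have $\partial_s\Xi_L=\delta's^{-1}t_L\chi_L^2+O(s^{\delta-\delta'-1})$ and $i[h,\Xi_L]=-(Ls^{\delta'})^{-1}\chi_LZ_s\chi_L$. By \eqref{HS2} and Lemma \ref{calc},
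$$\bD_j\Xi_L=\delta's^{-1}t_L\chi_L^2-(Ls)^{-1}\chi_LA\chi_L+O(s^{-1-}).$$
We multiply by $\Theta$ on both sides and commute $\Theta$ with $\chi_L$. By \eqref{fA} the error is $O(s^{1-3\delta})$. Thus $\Theta(\bD_j\Xi_L)\Theta=N_L+O(s^{-1-})$, where
$$N_L:=s^{-1}\Theta(\delta't_L-2/L)\chi_L^2\Theta+(Ls)^{-1}\chi_L\Theta(2-A)\Theta\chi_L.$$
Here $N_L\ge0$, because $t_L\ge1$ on $\supp\chi_L$, $\delta'>2/L$, and $(2-t)\theta(t)^2\ge0$. So $\bD_j\Phi_L-N_L$ is integrable for $j=0,1$. It follows that $N_L^{1/2}$ is smooth and that $\bD_j\Phi_L$ is integrable.

(iii) The same computation shows that
$$\partial_s(\Theta(1-\Xi_L)\Theta U_j\varphi,U_j\varphi)\le e(s),$$
with $e\in L^1(1,\infty)$ independent of $L$. Integrate from $s_1$ to $s$, and let $s\to\infty$, then $L\to\infty$, and then $s_1\to\infty$. Since $\Xi_L(s_1)\to1$ strongly as $L\to\infty$, and by \eqref{Theta}, we obtain \eqref{conf}. By \eqref{Theta} again, \eqref{conf} also holds with $\Phi_L$ in place of $\Xi_L$.

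(iv) Fix $L$. On $\supp\Xi_L$ we have $|z|\le2Ls^{\delta'}$. Moving $\Xi_L$ next to $\cV_1-\cV_0$ and using \eqref{Vest} and \eqref{fA}, we get
$$(k_1-k_0)\Phi_L=O(s^{\delta'-1-\mu})+O(s^{1-2\delta-\mu})=O(s^{-1-}).$$
Hence the family in braces in
$$\partial_s(U_{1-j}^*\Phi_LU_j)=U_{1-j}^*\{\bD_j\Phi_L+i(k_j-k_{1-j})\Phi_L\}U_j$$
is integrable. By the Cauchy--Schwarz inequality, $U_{1-j}^*\Phi_LU_j$ converges strongly. By (iii), $U_{1-j}^*U_j\varphi$ satisfies the Cauchy criterion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}]
Part (2) follows from Lemmas \ref{vel} and \ref{slow} with $j=0$.

For (1), the case $\varphi\perp\ker B_1$ follows from Lemma \ref{vel} with $\varphi_0=0$, since the commutator of $\psi$ and $\theta(|z|/(\epsilon s))$ tends to zero. Let $\varphi\in\ker B_1$. Put $\varphi_1:=\lim U_0^*U_1\varphi$ and $\varphi_0:=P\varphi_1$. It suffices to prove $\|\psi U_0(1-P)\varphi_1\|_\slab=0$. Since $\cT_p(H^a)$ is closed and countable, $1-P$ is a strong limit of operators $q(H^a)$ with $q\in C_0^\infty(\mathbb R\setminus\cT_p(H^a))$. So we only need to show that for such $q$
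\begin{equation}\label{cont}
\|q(H^a)\psi U_0\varphi_1\|_\slab=0.
\end{equation}

Choose $l$ with $1<2l<\mu/\delta'$, and set $G:=\jb z^{-l}q(H^a)\psi$. By Lemma \ref{LAP}, $\jb z^{-l}q(H^a)$ is Kato smooth for $H^a$. It commutes with $\Delta_y$, so it is Kato smooth for $h$. Recall that a bounded operator $G'$ is Kato smooth for $h$ if and only if $\|G'1_J(h)\|^2\le C|J|$ for all intervals $J$ \cite[Theorem XIII.25]{RS}. Since $|\kappa'|$ is bounded below on $I$, it follows that $G$ is Kato smooth for $\kappa(h)$. Therefore
$$S:=\int_0^\infty e^{-it\kappa}G^*Ge^{it\kappa}dt$$
is bounded, and $\bD_0S=-G^*G+O(s^{-\mu})$. This gives $\int_1^\rho\|GU_0\varphi_1\|^2ds=O(\rho^{1-\mu})$. Consequently, for fixed $L$,
$$\rho^{-1}\int_1^\rho\|\Xi_Lq(H^a)\psi U_0\varphi_1\|^2ds=O(\rho^{2l\delta'-\mu})\to0.$$
On the other hand, $[\Xi_L,q(H^a)\psi]\to0$ and $U_0\varphi_1-U_1\varphi\to0$. By \eqref{conf}, $\|(1-\Xi_L)q(H^a)\psi U_0\varphi_1\|_\slab\to0$ as $L\to\infty$. This proves \eqref{cont}.
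\end{proof}

\section{Asymptotic behaviors of solutions to nonhomogeneous equations}\label{sec7}
In this section we prove Theorem \ref{expan}. Given $\omega_0\in C_a'$, we use the notation of sections \ref{sec5} and \ref{sec6} and set
$$m(x):=\eta(s/s_0)\,s\,\theta\Bigl(\frac{4|y|}{\epsilon_0s}\Bigr)\,\theta\Bigl(\frac12\ell^a\Bigl(\frac{4z}{\epsilon_0s}\Bigr)\Bigr),$$
omitting the last factor if $a=a_{\min}$. This function is supported in $\Gamma$, and $m_\infty(\omega_0)=1$. It is admissible: for $b\le a$ this follows from the admissibility of $\ell^a$, and for $b\nleq a$ from the choice of $\Gamma$. We take its constant $c$ so small that $\theta_b=0$ on $\Gamma$ for $b\nleq a$. Then on $\Gamma$
\begin{equation}\label{HVm}
H-V_m=D_s^2+h+\cV_1-V',\qquad V':=\sum_{b\le a}(1-\theta_b)V_b^s.
\end{equation}
The operator $V'\psi$ on $\cK$ and its adjoint are $O(s^{-1-\mu})$.

\begin{lem}\label{reduce}
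Let $u\in\cD_\lambda$, $\psi\in C_0^\infty(I)$ and $\psi_1:=\psi/(2\kappa)$. There are $\varphi^\pm\in\cK$ such that
$$\|\psi^2Mu-\psi_1(U_1^+\varphi^+-U_1^-\varphi^-)\|_\slab=0.$$
\end{lem}

\begin{proof}
The function $v:=Mu$ satisfies \eqref{loceq}. Write $\mathbf f=(\mathbf f_s,\mathbf f')$ and $D=(D_s,D')$ according to $X=\mathbb R\omega_0\oplus X'$. The functions $v$, $D_sv$ and $\mathbf f$ are in $\cB^*$ and are supported in $\Gamma$. Set
$$v^\pm:=D_sv-\mathbf f_s\pm k_1v.$$
By \eqref{loceq} and \eqref{HVm} we have, for distributions in $s$ with values in $H^{-2}(X')$,
$$(D_s\mp k_1)v^\pm=D'\cdot\mathbf f'\pm k_1\mathbf f_s+f_0+\{\lambda-h-\cV_1-k_1^2+V'\pm(D_sk_1)\}v.$$
Apply $\psi$, which maps $H^{-2}(X')$ to $\cK$, and use \eqref{ksq}. With $\mathbf g:=-2im''Du$ we obtain
$$(D_s\mp k_1)\psi v^\pm=\psi D'\cdot\mathbf g'\pm k_1\psi\mathbf g_s+e^\pm,\qquad e^\pm\in L^1(ds;\cK).$$
In particular $\psi v^\pm$ is locally absolutely continuous. For $\varphi\in\cK$ and $w:=\eta\psi U_1^\pm\varphi$ it follows that for $s\ge2$
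$$D_s((U_1^\pm)^*\psi v^\pm,\varphi)=(\mathbf g(s),Dw(s))+(e^\pm(s),U_1^\pm\varphi).$$
Choose $\ell$ for $m$ as in Lemma \ref{convex} (2). By Lemma \ref{approx}, for large $s_1$ the integral of the modulus of the right side over $s\ge s_1$ is at most
$$C\|\varphi\|\Bigl\{\Bigl(\int_{s\ge s_1}\ell''[\nabla u]dx\Bigr)^{1/2}+\int_{s_1}^\infty\|e^\pm\|ds\Bigr\}.$$
By Lemma \ref{rad} the expression in braces tends to zero as $s_1\to\infty$. So $(U_1^\pm)^*\psi v^\pm$ converges in norm to some $\varphi^\pm$. The lemma follows, since $\psi_1\psi(v^+-v^-)=2\psi_1\psi k_1v=\psi^2v+O(s^{-\mu})v$.
\end{proof}

The next lemma removes the energy cutoff. It is the reason why thresholds need not be excluded.

\begin{lem}\label{cutoff}
Let $u\in\cD_\lambda$. Then $Mu\simeq m_\infty(\hat x)D_ru$. If $\tau>0$, $0\le\psi\le1$ and $\psi=1$ on $\sigma(h)\cap(-\infty,\lambda-\tau^2]$, then $\|(1-\psi^2)Mu\|_\slab\le C\tau$, with $C$ independent of $\psi$ and $\tau$.
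\end{lem}

\begin{proof}
The fields $\nabla m_\infty$ and $m_\infty(\omega)(\omega\cdot\omega_0)^{-1}\omega_0$ are compatible, and both have radial component $m_\infty$. With $\tilde u:=s^{-1}mu$, Lemma \ref{radial} gives
$$Mu\simeq m_\infty(\hat x)D_ru\simeq D_s\tilde u.$$
By \eqref{short} and the decay of $I_a^l$ on $\Gamma$, we have $D_s^2\tilde u\simeq(\lambda-h)\tilde u$. Put $\Psi:=1-\psi^2$, so that $\Psi(\lambda-h)\Psi\le\tau^2$. Integration by parts gives
\begin{align*}
\int\theta(s/\rho)\|\Psi D_s\tilde u\|^2ds&=\int\theta(s/\rho)(\Psi(\lambda-h)\tilde u,\Psi\tilde u)ds+o(\rho)\\
&\le\tau^2\int_1^{2\rho}\|\tilde u\|^2ds+o(\rho),
\end{align*}
which proves the estimate.
\end{proof}

\begin{pro}\label{main}
If $\lambda\in\mathbb R$ and $u\in\cD_\lambda$, then $D_ru\in\cW_\lambda$.
\end{pro}

\begin{proof}
Call $\omega\in\mathbb S^{n-1}$ good if $q(\hat x)D_ru\in\cW_\lambda$ for some continuous $q$ with $q(\omega)\ne0$. By Lemma \ref{waves} (2) and a partition of unity, $q(\hat x)D_ru\in\cW_\lambda$ whenever $q$ is continuous and $\supp q$ consists of good points. It is therefore enough to show that every point is good. We argue by induction on $a$. Let $\omega_0\in C_a'$, and suppose that the points of $C_b'$ are good for all $b<a$. By Lemma \ref{cutoff} it suffices to prove that $v:=Mu\in\cW_\lambda$.

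Let $q\in C(\mathbb S^{n-1})$ be supported in $\{\omega\cdot\omega_0>0\}$, with $0\le q\le1$ and $q=1$ on $\supp m_\infty$. For $\epsilon>0$, the function $q_\epsilon:=q(\hat x)\theta(|z|/(\epsilon s))$ is a continuous function of $\hat x$. On the sphere, $(1-q_\epsilon)m_\infty$ is supported in $\bigcup_{b<a}C_b'$; it vanishes if $a=a_{\min}$. Hence $(1-q_\epsilon)v\in\cW_\lambda$ for every $\epsilon$.

Given $\tau>0$, choose $\psi\in C_0^\infty((-\infty,\lambda))$ as in Lemma \ref{cutoff}, and then $I\supset\supp\psi$. Take $\varphi^\pm$ from Lemma \ref{reduce}, and the corresponding $\varphi_0^\pm\in\Ran P$ from Proposition \ref{dich} (1). By Lemma \ref{bound}, $w:=\eta(s)\psi_1(U_0^+\varphi_0^+-U_0^-\varphi_0^-)$ belongs to $\cW_\lambda$, and so does $q_\epsilon w$. By Lemmas \ref{reduce} and \ref{cutoff} and Proposition \ref{dich},
$$\limsup_{\epsilon\to0}\|v-(1-q_\epsilon)v-q_\epsilon w\|_\av\le\limsup_{\epsilon\to0}\|q_\epsilon(v-w)\|_\slab\le C\tau.$$
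Since $\tau$ is arbitrary, $v\in\cW_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expan} except \eqref{uexp}]
By Proposition \ref{main}, $D_ru$ has an expansion \eqref{orthexp} with coefficients $g_\alpha^\pm$. Let $w=w_\alpha^\pm[g]$ with smooth $g$. Integration by parts in $r$ gives
$$\int_{1<r<\rho}(D_ru\,\bar w-u\,\overline{D_rw})dx=-i\int_{r=\rho}u\bar w\,dS+O(\log\rho).$$
On the shell $\{\rho<r<\rho+1\}$ the $H^1$-norm of $u$ is $O(\rho^{1/2})$. That of $w$ is $o(\rho^{1/2})$. Indeed, for fixed $L$ the region $|x^a|\le L$ contributes $O(1)$, and the rest contributes at most $C\rho^{1/2}\|u_\alpha\|_{H^1(|x^a|>L)}$. By the trace theorem the surface integral is $o(\rho)$. Lemma \ref{waves} (3) now shows that $(u,w)_\av$ exists and
$$(g_\alpha^\pm,g)=\pm\lambda_\alpha^{1/2}(u,w_\alpha^\pm[g])_\av.$$
This extends to $g\in L^2(C_a)$ by density. Thus $Q_\alpha^\pm u=\pm\lambda_\alpha^{-1/2}g_\alpha^\pm$, and \eqref{Drexp} holds. The bound on $Q^\pm u$ is Bessel's inequality. Green's formula gives
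$$\operatorname{Im}\int_{r<\rho}u\,\overline{(H-\lambda)u}\,dx=\operatorname{Re}\int_{r=\rho}D_ru\,\bar u\,dS.$$
Averaging in $\rho$, we get $\operatorname{Im}(u,(H-\lambda)u)=\operatorname{Re}(D_ru,u)_\av$. Inserting \eqref{Drexp} gives \eqref{flux}.
\end{proof}

A channel wave need not belong to $\cD_\lambda$, because we assume no decay of $u_\alpha$. Part (2) of the next lemma is a substitute.

\begin{lem}\label{dense}
Let $\lambda\in\cE$.
\begin{itemize}
\item[(1)] $\|u\|_\av\le C\|D_ru\|_\av$ for $u\in\cD_\lambda$.
\item[(2)] Every channel wave is a limit in $\|\cdot\|_\av$ of elements of $\cD_\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $u_\rho:=\theta(r/\rho)\eta(4r/\rho)u$. Since the cutoff is radial,
$$\limsup_{\rho\to\infty}\|(H-\lambda)u_\rho\|_\cB\le C\|D_ru\|_\av.$$
From $u_\rho=R(\lambda+i0)(H-\lambda)u_\rho$ we get $\limsup_{\rho\to\infty}\rho^{-1}\int_{\rho/2<r<\rho}|u|^2dx\le C\|D_ru\|_\av^2$. Summation over dyadic shells gives (1).

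(2) By complex conjugation it suffices to treat outgoing waves, since $\bar u_\alpha$ lies in the same eigenspace as $u_\alpha$. By density and a partition of unity it suffices to treat $w_\alpha^+[m_\infty g]$, where $m$ is associated with some $\omega_0\in C_a'$ and $g\in C^\infty(C_a)$ is supported in $\{\omega\cdot\omega_0>1/2\}$.

(i) We first represent $w_0:=w_\alpha^+[g]$ by the evolution $U_1^+$. The derivatives of $w_0$ up to order two are bounded in $\cK$, uniformly in $s$. By the eikonal equation, $\|(D_s^2+h+\cV_0-\lambda)w_0(s)\|=O(s^{-1-\mu})$. Choose $I$ and $\psi$ with $\psi=1$ on $[E_\alpha,\lambda-\lambda_\alpha/4]$. By \eqref{ksq}, $(D_s-k_0)\psi(D_s+k_0)w_0\in L^1(ds;\cK)$. Hence
$$\psi(D_s+k_0)w_0=U_0^+\varphi_0+o(1)$$
for some $\varphi_0\in\Ran P$, where $o(1)$ refers to the norm of $\cK$ as $s\to\infty$.

Put $E(\omega):=\lambda-\lambda_\alpha(\omega\cdot\omega_0)^2$. Differentiation shows that $hw_\alpha^+[g]=w_\alpha^+[Eg]+o(1)$. Applied to $g/(E-\xi)$, $\xi\notin\mathbb R$, this gives $f(h)w_0=w_\alpha^+[f(E)g]+o(1)$ for $f(t)=(t-\xi)^{-1}$. By uniform approximation the same holds for all $f\in C_0^\infty(\mathbb R)$. Also $D_sw_0=w_\alpha^+[\kappa(E)g]+o(1)$, and $\psi(E)=1$ on $\supp g$. With $\psi_1=\psi/(2\kappa)$ we conclude that $w_0=\psi_1U_0^+\varphi_0+o(1)$.

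By Proposition \ref{dich} (2) there is $\varphi\in\cK$ such that $w:=\eta\psi_1U_1^+\varphi$ satisfies $w-w_0=o(1)$. The second derivatives of $w-w_0$ are bounded in $\cK$, so $\nabla(w-w_0)=o(1)$ by interpolation. By Lemma \ref{waves} (3),
\begin{equation}\label{Mw}
Mw\simeq Mw_0\simeq\lambda_\alpha^{1/2}w_\alpha^+[m_\infty g].
\end{equation}

(ii) We now correct $Mw$ by a function which is small in $\cB^*$. By \eqref{west} and \eqref{short}, the restriction of $(H-\lambda)w$ to $\Gamma$ is in $\cB$. So \eqref{loceq} holds with $w$ in place of $u$. For $f\in\cB$ and $u':=R(\lambda+i0)f$ set
$$\Lambda_\rho(f):=\int_{r>\rho}\bigl(Du'\cdot\bar{\mathbf f}+u'\bar f_0+V_mu'\,\overline{Mw}\bigr)dx.$$
We estimate the term containing $m''$ by Lemmas \ref{convex} (2), \ref{rad} and \ref{approx}, and the other terms by \eqref{ell} and \eqref{short}. This gives $|\Lambda_\rho(f)|\le\epsilon_\rho\|f\|_\cB$ with $\epsilon_\rho\to0$ as $\rho\to\infty$. Thus $\Lambda_\rho(f)=(f,v_\rho)$ with $\|v_\rho\|_{\cB^*}\le\epsilon_\rho$.

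Let $\phi\in H^2(X)$ have compact support in $\{r>\rho\}$, and take $f=(H-\lambda)\phi$. Then $u'=\phi$, and \eqref{loceq} gives $\Lambda_\rho(f)=(f,Mw)$. So $v:=Mw-v_\rho$ is a weak solution of $(H-\lambda)v=0$ in $\{r>\rho\}$. For $\phi\in C_0^\infty(\{r>\rho\})$ we have $(H-\lambda)\phi v=[-\Delta,\phi]v$, which shows first that $v\in H^1_{loc}$ and then that $v\in H^2_{loc}$ there. Hence $\eta(r/(2\rho))v\in\cD_\lambda$. Its distance from $Mw$ in $\|\cdot\|_\av$ is at most $C\epsilon_\rho$, and \eqref{Mw} completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{uexp}]
Let $w$ be a partial sum of the series such that the omitted coefficients have norm less than $\epsilon$ in $\fh_\lambda\oplus\fh_\lambda$. By Lemma \ref{dense} (2) there is $u'\in\cD_\lambda$ with $\|u'-w\|_\av<\epsilon$. Bessel's inequality gives $\|Q^\pm(u-u')\|\le2\epsilon$. The numbers $\lambda_\alpha$ are bounded, so \eqref{Drexp} and Lemma \ref{dense} (1) give $\|u-u'\|_\av\le C\epsilon$. Hence $\|u-w\|_\av\le(C+1)\epsilon$.
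\end{proof}

\section{Generalized Fourier transforms and equivalence of the scattering matrices}\label{sec8}
In this section $\lambda\in\cE$. Since $\cT_p(H)$ is closed, the numbers $\lambda_\alpha$ of the open channels lie in a compact subset of $(0,\infty)$.

\begin{proof}[Proof of Theorem \ref{gfe} (1)]
Let $f\in L^{2,1}$ and $d(\lambda):=\pi^{-1}\operatorname{Im}(R(\lambda+i0)f,f)$. Applying \eqref{flux} to $R(\lambda\pm i0)f$, we get
\begin{equation}\label{twoside}
\|\cG^\pm(\lambda)f\|^2=d(\lambda)+\pi^{-1}\sum_\alpha\lambda_\alpha^{1/2}\|Q_\alpha^\mp R(\lambda\pm i0)f\|^2.
\end{equation}
For a compact interval $J\subset\cE$, Lemma \ref{Skib} and Stone's formula give
$$\int_J\|\cG^\pm(\lambda)f\|^2d\lambda=\sum_\alpha\|(W_\alpha^\pm)^*1_J(H)f\|^2\le\|1_J(H)f\|^2=\int_Jd(\lambda)d\lambda.$$
So $\|\cG^\pm(\lambda)f\|^2\le d(\lambda)$ almost everywhere. The left side is lower semicontinuous by Lemma \ref{Skib}, and $d$ is continuous by Lemma \ref{LAP}. Hence the inequality holds on all of $\cE$. Comparing with \eqref{twoside}, we obtain \eqref{parseval} and $Q^\mp R(\lambda\pm i0)f=0$.

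The vector $\cG^\pm(\lambda)f$ has weakly continuous components and a continuous norm, so it is continuous. All these assertions extend to $f\in\cB$ by density and the locally uniform bound in Lemma \ref{LAP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sme} and Theorem \ref{gfe} (2)]
(i) Polarization of \eqref{flux} gives, for $u,v\in\cD_\lambda$,
$$(u,(H-\lambda)v)-((H-\lambda)u,v)=2i\sum_\alpha\lambda_\alpha^{1/2}\{(Q_\alpha^+u,Q_\alpha^+v)-(Q_\alpha^-u,Q_\alpha^-v)\}.$$
Take $u\in\cN_\lambda$ and $v=R(\lambda\pm i0)f$ with $f\in\cB$. By Theorem \ref{gfe} (1),
\begin{equation}\label{repr}
(u,f)=\pm2i\sum_\alpha\lambda_\alpha^{1/2}(Q_\alpha^\pm u,Q_\alpha^\pm R(\lambda\pm i0)f).
\end{equation}
It follows that $\|u\|_{\cB^*}\le C\|Q^\pm u\|$. By \eqref{ell}, $\cN_\lambda$ is closed in $\cB^*$. So $Q^\pm$ is injective on $\cN_\lambda$ and has closed range there.

By Lemma \ref{dense} (2), $Q^\pm\cD_\lambda$ is dense in $\fh_\lambda$. For $u\in\cD_\lambda$ the function $u-R(\lambda\mp i0)(H-\lambda)u$ belongs to $\cN_\lambda$ and has the same image under $Q^\pm$ as $u$. Thus $Q^\pm:\cN_\lambda\to\fh_\lambda$ are isomorphisms.

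(ii) Taking $u=P_{\alpha,-}(\lambda)g$ and $u=P_{\alpha,+}(\lambda)\cR g$ in \eqref{repr}, with the upper and the lower sign respectively, we obtain the formulas for the adjoints. By \eqref{repr}, $\cG^\pm(\lambda)^*$ is the composition of $P_\mp(\lambda)$ with an isomorphism of $\fh_\lambda$, and so it is bounded below. By the closed range theorem $\cG^\pm(\lambda)$ is onto. This proves Theorem \ref{gfe} (2).

(iii) By (i), $Q^+P_+(\lambda)$ is a bijection of $\fh_\lambda$. By \eqref{flux} it preserves $\sum_\alpha\lambda_\alpha^{1/2}\|g_\alpha\|^2$. The definition \eqref{Sform} can be written as
$$\hat S_{\beta\alpha}(\lambda)=-c_\beta^+\Sigma_{\beta\alpha}(\lambda)(c_\alpha^-)^{-1}\cR,$$
and $|c_\alpha^\pm|^2=\pi^{-1}\lambda_\alpha^{1/2}$. Hence $\hat S(\lambda)$ is unitary.

For $f\in\cB$ the function $u:=R(\lambda+i0)f-R(\lambda-i0)f$ belongs to $\cN_\lambda$. By Theorem \ref{gfe} (1) its data are $Q_\alpha^+u=(c_\alpha^+)^{-1}\cG_\alpha^+(\lambda)f$ and $Q_\alpha^-u=-(c_\alpha^-)^{-1}\cR\cG_\alpha^-(\lambda)f$. Therefore
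\begin{equation}\label{link}
\hat S(\lambda)\cG^-(\lambda)=\cG^+(\lambda).
\end{equation}
As $\lambda'\to\lambda$ we get
$$\hat S(\lambda')\cG^-(\lambda)f=\cG^+(\lambda')f+\hat S(\lambda')(\cG^-(\lambda)-\cG^-(\lambda'))f\to\hat S(\lambda)\cG^-(\lambda)f.$$
Since $\cG^-(\lambda)$ is onto, $\hat S$ is strongly continuous.

(iv) Let $\mathbf F^\pm f:=(F_\alpha(W_\alpha^\pm)^*f)_\alpha$, where $\alpha$ now runs over all channels. By Lemma \ref{Skib} and \eqref{link}, $\mathbf F^+f=\hat S(\cdot)\mathbf F^-f$ for $f\in\cB$, and hence for all $f\in L^2(X)$. By Lemma \ref{Skib} we also have $\mathbf F^-(\mathbf F^-)^*=1$. Thus $\mathbf F^+(\mathbf F^-)^*$ is the direct integral of $\hat S(\lambda)$. Its entries are the operators $F_\beta(W_\beta^+)^*W_\alpha^-F_\alpha^*$.
\end{proof}

\begin{thebibliography}{AIIS}
\bibitem[AIIS]{AIIS} T. Adachi, K. Itakura, K. Ito and E. Skibsted, \emph{New methods in spectral theory of $N$-body Schr\"odinger operators}, Rev. Math. Phys. \textbf{33} (2021); arXiv:1804.07874.
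\bibitem[As]{As} S. Ashida, \emph{Scattering matrices and generalized Fourier transforms in long-range $N$-body problems}, arXiv:1811.07527 (November 2018).
\bibitem[De]{De} J. Derezi\'nski, \emph{Asymptotic completeness of long-range $N$-body quantum systems}, Ann. of Math. \textbf{138} (1993), 427--476.
\bibitem[GY]{GY} Y. G\^atel and D. Yafaev, \emph{On solutions of the Schr\"odinger equation with radiation conditions at infinity: the long-range case}, Ann. Inst. Fourier \textbf{49} (1999), 1581--1602.
\bibitem[Ho]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators IV}, Springer, 1985.
\bibitem[II]{II} T. Ikebe and H. Isozaki, \emph{A stationary approach to the existence and completeness of long-range wave operators}, Integral Equations Operator Theory \textbf{5} (1982), 18--49.
\bibitem[IS]{IS} K. Ito and E. Skibsted, \emph{Scattering theory for $C^2$ long-range potentials}, arXiv:2408.02979.
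\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics}, Vols. I and IV, Academic Press, 1972 and 1978.
\bibitem[Sk1]{Sk1} E. Skibsted, \emph{Stationary scattering theory: the $N$-body long-range case}, Comm. Math. Phys. (2023); arXiv:2111.13077.
\bibitem[Sk2]{Sk2} E. Skibsted, \emph{Green functions and completeness; the $3$-body problem revisited}, arXiv:2205.15028.
\bibitem[Sk3]{Sk3} E. Skibsted, \emph{Stationary completeness: the $N$-body short-range case}, arXiv:2306.07080.
\bibitem[SV]{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem[Va]{Va} A. Vasy, \emph{Scattering matrices in many-body scattering}, Comm. Math. Phys. \textbf{200} (1999), 105--124.
\bibitem[Ya]{Ya} D. Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. \textbf{154} (1993), 523--554.
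\end{thebibliography}

\end{document}
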